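\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Pic}{{\rm Pic}_{C,\mathfrak{m}}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AJ}{{\rm AJ}}
\newcommand{\sym}{{\rm sym}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\HH}{{\rm H}}

\begin{document}

\title{Blow-ups and equidistribution in ray classes of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Frobenius traces of any $\ell$-adic sheaf on a curve over a large finite field are equidistributed in the ray classes of an arbitrary modulus, with level of distribution close to $1$, in every characteristic. The proof rests on a local acyclicity theorem for sheaves of any rank on blow-ups of symmetric products.
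\end{abstract}

\section{Introduction}

Fix a smooth projective geometrically connected curve $C$ of genus $g$ over a finite field $\Fq$ of characteristic $p$. Given a modulus $\m>0$ with complement $U$, each effective divisor $D$ on $U$ has a class $[D]$ in the ray class group $\Pic(\Fq)$. If $n\geq\deg\m+2g$, a class of degree $n$ contains exactly $q^h$ such divisors, where
\[
h:=n-\deg\m+1-g.
\]
Class field theory tells us which Galois representations give functions of $D$ that depend only on $[D]$. We show that all the others cancel within every single class, even when $h$ is a small multiple of $n$.

Identify $\Ql$ with $\mathbb{C}$ for a prime $\ell\neq p$. Let $\cF$ be a constructible $\Ql$-sheaf on $C$ of generic rank $r\geq1$, mixed of weights $\leq0$, with no section of finite support. Its ramification is arbitrary, also at the points of $\m$. Define functions on effective divisors by
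\[
\sum_D\lambda(D)D=\prod_P\det(1-{\rm Fr}_P\cdot P\,|\,\cF_{\bar P})^{-1},\qquad
\sum_D\mu(D)D=\prod_P\det(1-{\rm Fr}_P\cdot P\,|\,\cF_{\bar P}),
\]
where divisors are multiplied formally by adding them. Put $\Lambda(eP)=\deg P\cdot{\rm tr}({\rm Fr}_P^e|\cF_{\bar P})$ for a closed point $P$ and $e\geq1$, and $\Lambda(D)=0$ for other $D$.

A character $\chi$ of $\Pic^0(\Fq)$ is the trace function of a rank one sheaf on $\Pic^0$, given by the Lang isogeny, and so determines a rank one sheaf on $U_{\overline{\mathbb{F}}_q}$. Let $\Xi$ be the set of $\chi$ for which this sheaf is a Jordan--H\"older constituent of $\cF$ at the generic point. It has at most $r$ elements. For $c\in\Pic^n(\Fq)$ and $f\in\{\lambda,\mu,\Lambda\}$, the expected main term is
\[
M_f(c):=\frac{1}{\#\Pic^0(\Fq)}\sum_{\chi\in\Xi}\ \sum_{D\in U^{(n)}(\Fq)}f(D)\chi(c-[D]).
\]
Let $\nu$ be the number of geometric points in the support of $\m$, and put
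\[
w:=\min\left\{\frac{3h}{4},\ \frac{n}{p},\ \frac{h}{p}+\nu\right\}.
\]

\begin{thm}\label{main}
There is a constant $A$, depending only on $C$ and $\cF$, such that
\[
\Bigl|\sum_{[D]=c}f(D)-M_f(c)\Bigr|\leq A\,(6r)^n\,q^{(h+w)/2}
\]
for every modulus $\m>0$, every $n\geq\deg\m+2g$, every $c\in\Pic^n(\Fq)$ and every $f\in\{\lambda,\mu,\Lambda\}$.
\end{thm}

\begin{cor}\label{level}
Let $\varepsilon>0$ and assume $q\geq(6r)^{16/\varepsilon}$. Uniformly for all $\m$, $n$ and $c$ as above with $\deg\m\leq(1-\varepsilon)n$, we have
\begin{align*}
\sum_{[D]=c}f(D)&=M_f(c)+O\bigl(q^{15h/16}\bigr),\\
\sum_{P\ {\rm prime},\ [P]=c}{\rm tr}({\rm Fr}_P|\cF_{\bar P})&=\frac{M_\Lambda(c)}{n}+O\bigl(q^{15h/16}\bigr).
\end{align*}
\end{cor}

For the constant sheaf, $M_\Lambda(c)=\#U(\mathbb{F}_{q^n})/\#\Pic^0(\Fq)$. Thus the primes of any function field with $q\geq6^{16/\varepsilon}$ have level of distribution $1-\varepsilon$ for each individual modulus, and the exponent in Linnik's theorem is at most $1/(1-\varepsilon)$. Artin representations give Chebotarev's theorem in ray classes in the same range. If $\cF$ is generically irreducible and $r\geq2$, then $\Xi$ is empty. By \cite{Laf}, we obtain a power saving for the Hecke eigenvalues of every unitary cuspidal representation of ${\rm GL}_r$. On $\PP^1$, ray classes include arithmetic progressions to arbitrary moduli and short intervals.

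The Riemann hypothesis bounds the error by about $q^{n/2}$, which is useful only for $\deg\m<n/2$. For the constant sheaves on $\PP^1$, this barrier has been crossed in several cases. Sawin and Shusterman \cite{SS} treated the M\"obius function, and primes up to level $1/2+1/126$, for $p$ odd and $q$ large in terms of $p$. Sawin treated divisor functions in short intervals \cite{Short}, and then primes and other factorization functions for squarefree moduli, with level tending to $1$ as $q$ grows \cite{Sqfree}. In the last case his exponent is better than ours. Some loss depending on $p$ is unavoidable in general \cite{Wild}. Like these results, ours says nothing new when $q$ is small.

The restriction to squarefree moduli in \cite{Sqfree} comes from a compactification of the Abel--Jacobi map, and Sawin suggests there that another one might serve for general moduli. We use the compactification introduced by Takeuchi \cite{Tak} (see also Guignard \cite{Gui}) to complete Deligne's proof of geometric class field theory. It is an open subscheme $\widetilde{C}^{(n)}_\m$ of a blow-up of $C^{(n)}$, and it fits in a factorization
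\[
\AJ:U^{(n)}\overset{j}{\hookrightarrow}\widetilde{C}^{(n)}_\m\overset{\pi}{\longrightarrow}\Pic^n
\]
in which $\pi$ is a $\PP^h$-bundle. Takeuchi shows that the symmetric power of a character with ramification bounded by $\m$ is unramified along the boundary, and hence constant on the fibers of $\pi$. For a general sheaf this is false, but the following survives. Let $\cK$ be the direct image of $\cF^{\boxtimes n}$ by $\sym:C^n\to C^{(n)}$.

\begin{thm}\label{main2}
There is a constant $A$, depending only on $C$ and $\cF$, such that the following hold over $\overline{\mathbb{F}}_q$ for every $\m>0$ and $n\geq\deg\m+2g$.

1. Each closed fiber of $\pi$ contains a closed subset of dimension $\leq w+A$ outside which $\pi$ is locally acyclic relative to $j_!\cK$.

2. For $i\geq h+w+A+2$, the sheaf $R^i\AJ_!\cK$ is lisse. It is an iterated extension of multiplicative sheaves of rank one whose pull-backs to $U$ are generic constituents of $\cF$.
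\end{thm}

Local acyclicity is meant in the sense of vanishing cycles over curves; see the end of Section \ref{pre}. For $\m=0$ and symmetric powers of tame sheaves, acyclicity of the Abel--Jacobi map is due to Deligne; see \cite{OR}. The plan of comparing fibers by vanishing cycles and bounding Betti numbers by characteristic cycles is Sawin's \cite{Sqfree}. What is needed here in addition is control of the boundary. Changes of local coordinates on $C$ trivialize the family near most boundary points, provided that few multiplicities of $\m$ are divisible by $p$. When many of them are, $\cK$ is wildly ramified along the exceptional divisor even for constant $\cF$. We compute this ramification and show that its critical locus has large codimension.

Our conventions are as follows. In Sections \ref{pre} and \ref{blow} we work over $k:=\overline{\mathbb{F}}_q$, and points are $k$-points. Sheaves are constructible $\Ql$-sheaves. On curves they have quasi-unipotent local monodromy, as $\cF$ does by Grothendieck's theorem. The letter $A$ and the symbol $O(1)$ denote constants that depend only on $C$ and $\cF$. We write $\cL_\psi$ for the Artin--Schreier sheaf of a fixed non-trivial character of $\mathbb{F}_p$.

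\section{Preliminaries}\label{pre}

In this section we bound Betti numbers on linear systems, and then give a criterion for local acyclicity.

Let $\cF^{(n)}$ and $\cF^{[n]}$ be the parts of $\sym_*\cF^{\boxtimes n}$ on which $\mathfrak{S}_n$ acts trivially and by the sign. Write $*$ for convolution along the addition of divisors, and put $\cF_{a,b}:=\cF^{(a)}*\cF^{[b]}$. For $a+b=n$ this is a direct summand of $\cK$, so $\cF_{a,b}[n]$ is perverse.

\begin{pr}\label{betti}
Let $a+b=n>2g$, and let $Y$ be a linear subspace of a complete linear system $|L|\subset C^{(n)}$. Then
\[
\sum_i\dim\HH^i(Y,\cF_{a,b})\leq An^A(4r+1)^n.
\]
\end{pr}

Let $X\subset\PP^N$ be smooth and projective of dimension $n$. For a sheaf $K$ on $X$, let $y_d(K)$ be the Euler characteristic of $K$ on the intersection of $X$ with $n-d$ general hyperplanes. The next lemma combines Beilinson's basic lemma \cite[Lemma 3.3]{Bei} with a specialization argument of the kind used by Wan and Zhang \cite{WZ}.

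\begin{lm}\label{spec}
Assume that $K[n]$ is perverse. For any linear subspace $Y$ of $\PP^N$ contained in $X$,
\[
\sum_i\dim\HH^i(Y,K)\leq4(n+1)\sum_{d=0}^n|y_d(K)|.
\]
\end{lm}

\begin{proof}
If $Z\subset X$ has dimension $d$ and is locally defined by $n-d$ equations, then $K|_Z[d]$ is perverse. Indeed, it lies in ${}^pD^{\geq0}$ by \cite[4.1.10]{BBD}, and in ${}^pD^{\leq0}$ because $K$ is a sheaf.

Let $M$ be perverse on a scheme $Z$ mapping to $\PP^N$. Take general hyperplanes $H,H'$, let $u,u'$ be the inclusions of their complements in $Z$, and put $M^\natural:=u_!u^*Ru'_*u'^*M$. By generic base change \cite[Th.\ finitude, 1.9]{SGA}, the cone of $M\to Ru'_*u'^*M$ is $M|_{H'}(-1)[-1]$, and likewise for $u_!u^*M$. Hence $M^\natural$ is also $Ru'_*u'^*u_!u^*M$. If $Z$ is closed in $\PP^N$, Artin's vanishing theorem applied to the two expressions shows that $R\Gamma(Z,M^\natural)$ is concentrated in degree $0$. Its dimension
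\[
\delta(M)=\chi_c(Z\setminus(H\cup H'),M)
\]
is therefore non-negative and additive in $M$.

Let $Y_d$ be a general linear subspace of $Y$ of dimension $d$. The description of the cone shows that the sum of the Betti numbers of $\HH^*_c(Y_d\setminus H,K)$ exceeds that for $Y_{d-1}$ by at most $\delta(K|_{Y_d}[d])$. Thus
\begin{equation}\label{delta}
\sum_i\dim\HH^i(Y,K)\leq(n+1)\sum_d\delta(K|_{Y_d}[d]).
\end{equation}

Choose $n-d$ general hyperplanes containing $Y_d$. They cut out on $X$ a scheme $Z_0\supset Y_d$ of dimension $d$. The kernel of $K|_{Z_0}\to K|_{Y_d}$, shifted by $d$, is perverse. So $\delta(K|_{Y_d}[d])\leq\delta(K|_{Z_0}[d])$.

Deform the $n-d$ linear forms along a general line, and let $Z\to T$ be the resulting family over a neighborhood $T$ of $0$. Put $M=K|_Z[d+1]$. Since $Z\setminus H$ and $Z\setminus H'$ are affine over $T$, the direct image of $M^\natural$ on $T$ is perverse. The formation of $M^\natural$ commutes with restriction to $Z_0$ and to a general fiber $Z_t$, again by the description of the cone. As $\mathcal{H}^{-1}$ of a perverse sheaf on a curve has no section of finite support,
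\[
\delta(K|_{Z_0}[d])\leq\delta(K|_{Z_t}[d])=|y_d(K)-2y_{d-1}(K)+y_{d-2}(K)|,
\]
where $y_d=0$ for $d<0$. Now use (\ref{delta}).
\end{proof}

We use Saito's characteristic cycle $CC$ \cite{Sai}, defined for $\Ql$-sheaves by reduction modulo $\ell$ \cite[\S5]{UYZ}. It is additive, its germ at a point depends only on the restriction of the sheaf to the henselization, and it is compatible with external products \cite{SaiExt}. General linear sections are properly transversal to a singular support. So, by the pull-back and index formulas \cite[Theorems 7.6, 7.13]{Sai}, $y_d(K)$ depends only on $CC(K)$.

In the convolution ring $\bigoplus_nK_0(C^{(n)})$, the series $S_u(\cF):=\sum[\cF^{(n)}]u^n$ is multiplicative in short exact sequences. Its inverse is $\sum[\cF^{[n]}](-u)^n$. For $x\in K_0(C)$, let $x^{a,b}$ be the coefficient of $u^av^b$ in $S_u(x)S_v(x)^{-1}$. Then $[\cF]^{a,b}=(-1)^b[\cF_{a,b}]$. Put
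\[
x_\cF:=r[\Ql]-\sum_sa_s[\delta_s],\qquad a_s:=r-\dim\cF_s+{\rm Sw}_s(\cF),
\]
where $\delta_s$ is the skyscraper sheaf at $s$. Explicit formulas of the following type are due to Sawin \cite[Theorem 2.10]{Sup} and to Orgogozo and Riou \cite{OR}. We include a proof of the form we need, with wild ramification allowed.

\begin{lm}\label{cc}
We have $CC([\cF]^{a,b})=CC(x_\cF^{a,b})$.
\end{lm}

\begin{proof}
We use induction on $n=a+b$, for all curves and all sheaves at once. Let $\Delta$ be the difference of the two cycles. Suppose that $D=D_1+D_2$, with $D_1,D_2$ non-zero and disjoint. Near $D$, the class $x^{a,b}$ is a sum of external products $x^{a_1,b_1}\boxtimes x^{a-a_1,b-b_1}$ with $a_1+b_1=\deg D_1$. So $\Delta$ vanishes near $D$ by induction. It also vanishes near $ns$ if $\cF$ is lisse at $s$. Therefore $\Delta=\sum_s\epsilon_s[T^*_{ns}C^{(n)}]$, where $\epsilon_s$ depends only on $\dim\cF_s$ and the semisimplified monodromy at $s$.

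By the K\"unneth formula, $\chi(C^{(n)},x^{a,b})$ depends only on $\chi(C,x)$. By the Grothendieck--Ogg--Shafarevich formula, $\chi(C,\cF)=\chi(C,x_\cF)$. The index formula now gives $\sum_s\epsilon_s=0$.

Fix $s$. The semisimplified monodromy at $s$ is finite. By \cite{KG}, it is the monodromy at $0$ of a lisse sheaf on $\mathbb{G}_m$ whose monodromy at $\infty$ is finite and tame. Extend this sheaf to $0$ with a stalk of dimension $\dim\cF_s$. Pull it back by a cyclic covering of $\PP^1$ of degree $N$ prime to $p$, branched at $1$ and $\infty$, which kills the monodromy at $\infty$. We obtain a sheaf with at most $N$ singular points, all of the type of $s$. Hence $N\epsilon_s=0$.
\end{proof}

\noindent(Proof of Proposition \ref{betti})
Fix $x_0\in C$, and identify all components of the Picard scheme with the jacobian. For $n\geq\max\{2g-1,0\}$, the scheme $C^{(n)}$ is the bundle of lines in a Picard bundle $E_n$, and $\cO(1)$ is given by the divisor $H=x_0+C^{(n-1)}$. There are exact sequences $0\to\cO\to E_{n+1}^\vee\to E_n^\vee\to0$. Choose a very ample multiple $A_0\Theta$ of a theta divisor such that $E_n^\vee(A_0\Theta)$ is globally generated for the least $n$. Since $\HH^1(\cO(A_0\Theta))=0$, it is then globally generated for all $n$. So $\eta:=H+2A_0\Theta$ is very ample on $C^{(n)}$, with $A_0$ independent of $n$, and it embeds each $|L|$ linearly. By Lemmas \ref{spec} and \ref{cc}, it suffices to bound $y_d(x_\cF^{a,b})$ for this embedding.

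We have $S_u(x_\cF)=S_u(\Ql)^r\prod_s(1-[\delta_s]u)^{a_s}$. Thus $x_\cF^{a,b}$ is an integral combination of sheaves $\rho_*\Ql$, where $\rho:B=\prod_iC^{(n_i)}\to C^{(n)}$ adds the components to a fixed divisor. A cotangent vector at $D$ is an element of $\HH^0(\Omega^1_C|_D)$. If it is killed by $d\rho$, it vanishes at each point of $D$ outside the fixed divisor. So such vectors form a set of dimension $\leq n$, and the inverse image under $\rho$ of a general linear section is smooth. Consequently
\begin{equation}\label{chern}
y_d(\rho_*\Ql)=\int_Bc(T_B)\left(\frac{\eta}{1+\eta}\right)^{n-d}.
\end{equation}

We recall Macdonald's formulas \cite{Mac}. Let $\xi_1,\dots,\xi_{2g}$ be a symplectic basis of $\HH^1$ of the jacobian, and put $\omega_i=\xi_i\xi_{i+g}$, so that $\Theta=\sum\omega_i$. On $C^{(e)}$, for $I\subset\{1,\dots,g\}$ with $|I|\leq e$ and $\omega_I=\prod_{i\in I}\omega_i$,
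\[
c(T)=(1+H)^{e-2g+1}\prod_i(1+H-\omega_i),\qquad\int H^{e-|I|}\omega_I=1.
\]
A monomial containing exactly one of $\xi_i,\xi_{i+g}$ has integral $0$.

For commuting variables $x,\epsilon_1,\dots,\epsilon_g$ with $\epsilon_i^2=0$, put
\[
G(B):=\int_Bc(T_B)\exp\Bigl(xH+\sum_i\epsilon_i\omega_i\Bigr).
\]
The classes $H$ and $\xi_i$ pull back under $\rho$ to the sums of the corresponding classes on the factors. The mixed terms in $\rho^*\omega_i$ integrate to $0$. Hence $G(B)=\prod_iG(C^{(n_i)})$. Moreover $G(C^{(e)})$ is the coefficient of $H^e$ in $(1+H)^e\Phi(H)$, where
\[
\Phi(H)=(1+H)^{1-2g}\exp(xH)\prod_i\bigl(1+\epsilon_iH(1+H)\bigr).
\]
It follows that
\[
\sum_eG(C^{(e)})u^e=\frac{1}{1-u}\Phi\Bigl(\frac{u}{1-u}\Bigr)
=(1-u)^{2g-2}\exp\Bigl(\frac{xu}{1-u}+\frac{u\sum\epsilon_i}{(1-u)^2}\Bigr).
\]
Extend $G$ linearly and put $\chi=\chi(C,\cF)$. The value of $G$ on $x_\cF^{a,b}$ is the coefficient of $u^av^b$ in
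\[
\Bigl(\frac{1-v}{1-u}\Bigr)^{\chi}\exp\Bigl(rx\Bigl(\frac{u}{1-u}-\frac{v}{1-v}\Bigr)+r\sum_i\epsilon_i\Bigl(\frac{u}{(1-u)^2}-\frac{v}{(1-v)^2}\Bigr)\Bigr).
\]
So the value of $\int c(T)H^\alpha\omega_I$ on $x_\cF^{a,b}$ is bounded by the coefficient of $t^n$ in $(2rt)^{\alpha+|I|}(1-t)^{-\alpha-2|I|-2|\chi|}$. This is at most $An^A(2r)^\alpha\binom{n}{\alpha}$. The coefficient of $\eta^\beta$ in $(\eta/(1+\eta))^{n-d}$ is at most $2^\beta$ in absolute value, and $\Theta^{g+1}=0$. Hence (\ref{chern}) gives
\[
|y_d(x_\cF^{a,b})|\leq An^A\sum_\alpha(4r)^\alpha\binom{n}{\alpha}=An^A(4r+1)^n.
\]
\qed

\medskip

Let $\pi:X\to B$ be a morphism of smooth $k$-schemes, $K$ a sheaf on $X$, and $y\in X$. We say that $\pi$ is {\it locally acyclic at $y$ relative to $K$} if, for every morphism from a smooth pointed curve $(T,0)$ to $(B,\pi(y))$, the vanishing cycles of the pull-back of $K$ to $X\times_BT$ are zero at $(y,0)$. This depends only on the restriction of $K$ to the henselization $X_{(y)}$. It is preserved by extensions and direct summands.

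Let $z$ be a function on $X_{(y)}$. A {\it flow preserving $(K,z)$} is a morphism $\alpha:(\mathbb{A}^1\times X)_{(0,y)}\to X_{(y)}$ which is the identity over $0\in\mathbb{A}^1$ and satisfies $\alpha^*K\cong{\rm pr}^*K$ and $\alpha^*z=z$. Its {\it velocity} is the derivative of $\alpha(\cdot,y)$ at $0$.

\begin{lm}\label{flow}
Let $\mathcal{V}\subset T_yX$ be spanned by velocities of flows preserving $(K,z)$. Assume that $d\pi$ maps $\mathcal{V}$ onto $T_{\pi(y)}B$.

1. The morphism $\pi$ is locally acyclic at $y$ relative to $K$.

2. Let $\beta$ be a function such that $d\beta$ is non-zero on $\mathcal{V}\cap\ker d\pi$. Then the same holds relative to $K\otimes\cL_\psi(\beta/z)$, extended by zero along $z=0$.
\end{lm}

\begin{proof}
Put $\pi'=\pi$ and $B'=B$ in the first case. Put $\pi'=(\pi,\beta)$ and $B'=B\times\mathbb{A}^1$ in the second. Choose flows whose velocities map to a basis of the tangent space of $B'$, and compose them to a morphism $\alpha$ on $(\mathbb{A}^d\times X)_{(0,y)}$. Let $X_0$ be the fiber of $\pi'$ through $y$. Both
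\[
\alpha:\mathbb{A}^d\times X_0\to X\qquad\text{and}\qquad(\pi'\alpha,{\rm pr}):\mathbb{A}^d\times X_0\to B'\times X_0
\]
induce isomorphisms of henselizations. Under the resulting identification of $X$ with $B'\times X_0$, the morphism $\pi'$ is the first projection, while $K$ and $z$ come from $X_0$. In either case, $\pi$ has become the projection of a product to $B$, and the sheaf comes from the other factor. We conclude by \cite[Th.\ finitude, 2.16]{SGA}.
\end{proof}

\section{Local acyclicity on blow-ups of symmetric powers}\label{blow}

Write $\m=\sum m_PP$, and let $S$ be the set of points at which $\cF$ is not lisse. We recall from \cite[\S3]{Tak} the description of $\widetilde{C}^{(n)}_\m$. A point of $\Pic^n$ is a pair $c=(L,\phi)$, where $\phi$ is a generator of $L|_\m$. The fiber of $\pi$ over $c$ is the space $\PP(V)$ of lines in
\[
V:=\{s\in\HH^0(C,L)\mid s|_\m=z\phi\text{ for some }z\in k\}.
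\]
The subspace $z=0$ is $V_0:=\HH^0(C,L(-\m))$, of dimension $h$. The open subscheme $z\neq0$ of $\widetilde{C}^{(n)}_\m$ is $U^{(n)}$.

Local acyclicity can be checked on the $\mathbb{G}_m$-torsor $X$ of non-zero vectors $s$. Putting $D={\rm div}(s)$ and identifying $(L,s)$ with $(\cO(D),1)$, we see that $X$ parametrizes triples $(D,\phi,z)$ with $1=z\phi$ in $\cO(D)|_\m$.

Fix a point $y=(D,\phi,z)$ of $X$, and write $D=\sum e_xx$. Choose a local parameter $t$ at each point of $D$ and $\m$. A divisor close to $D$ is given near $x$ by a monic polynomial $f_x(t)$ of degree $e_x$. Over $X_{(y)}$, the sheaf $\cK$ is a direct sum of copies of $\bigotimes_x\cK_x$. Here $\cK_x$ is the direct image of $\cF^{\boxtimes e_x}$ from the scheme of orderings of the roots of $f_x$.

Suppose that $z=0$ at $y$. Near $P\in\m$, write $\phi=\varphi_P/f_P$, where $\varphi_P$ is a polynomial of degree $<m_P$ with invertible constant term. The equation $1=z\phi$ becomes
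\[
f_P=t^{m_P}g_P+z\varphi_P,
\]
with $g_P$ monic of degree $e_P-m_P$. So $z$ and the coefficients of the $\varphi_P$, of the $g_P$, and of the $f_x$ for $x\notin\m$ are coordinates at $y$. At the point $y$ we put
\[
\vartheta_P:=t\frac{d}{dt}\log\frac{s}{\phi}=e_P-t\frac{\varphi'_P}{\varphi_P}\ \in k[t]/(t^{m_P}).
\]
Let $o_P\leq m_P$ be its order of vanishing. It is positive exactly when $p\mid e_P$.

The tangent space of $\Pic^n$ is $\HH^1(C,\cO(-\m))$. A point of $X$ maps to the class of the id\`ele with components $f_P/\varphi_P$ on $\m$ and $f_x$ elsewhere. Consider a tangent vector $\partial$ at $y$ which fixes $z$. Up to a universal sign, $d\pi(\partial)$ is the class of the {\it principal part}
\begin{equation}\label{pp}
\bigl(\partial\log(f_P/\varphi_P)\bmod t^{m_P}\bigr)_{P\in\m},\qquad\bigl(\partial\log f_x\bmod\cO_x\bigr)_{x\notin\m}.
\end{equation}
This also holds when $z\neq0$ at $y$, the components on $\m$ being zero.

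Let $D_0$ be the reduced divisor formed by the points $x\in U\setminus S$ with $p\nmid e_x$, and put $\kappa:=\deg D_0$.

We make one reduction. For $P\in\m\cap S$, choose a finite Galois covering $\rho_P$ of $C_{(P)}$ which kills the semisimplified monodromy of $\cF$. On the punctured trait, $\cF$ is an iterated extension of direct summands of $\rho_{P*}\Ql$. To prove local acyclicity relative to $j_!\cK$, we may therefore define $\cK_P$ using $\rho_{P*}\Ql$ in place of $\cF$. We do so from now on.

\begin{lm}\label{velocity}
There are integers $l_P\geq0$, depending only on $\cF$ and zero for $P\notin S$, such that the following principal parts are those of velocities of flows preserving $z$ and every $\cK_x$.

1. The element $e_x/t$ at one point $x\in D_0$.

2. When $z=0$ at $y$, the element $t^l\vartheta_P$ at one point $P\in\m$, for any $l\geq l_P$.

\noindent Each flow changes only the coordinates attached to the point concerned.
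\end{lm}

\begin{proof}
1. Replace $f_x(t)$ by $f_x(t+\epsilon)$. This preserves $\cK_x$, because $\cF$ is constant on $C_{(x)}$.

2. Put $t_\epsilon=t(1+\epsilon t^l)$. By Hensel's lemma, $f_P(t_\epsilon)=v(t)\tilde f(t)$, where $\tilde f$ is monic of degree $e_P$ and $v$ is a unit near $t=0$. Put $\tilde\varphi=\varphi_P(t_\epsilon)/v\bmod t^{m_P}$. Then $\tilde f\equiv z\tilde\varphi\bmod t^{m_P}$, so $(f_P,\varphi_P)\mapsto(\tilde f,\tilde\varphi)$ is a flow fixing $z$. At $y$ we have $\tilde f=t^{e_P}$ and $v=(1+\epsilon t^l)^{e_P}$. This gives the stated principal part.

The substitution $t\mapsto t_\epsilon$ identifies the roots of $\tilde f$ with those of $f_P$. So $\cK_P$ is preserved if $P\notin S$. For $P\in S$, it is enough to lift the substitution to the covering $\rho_P$. Write the covering as $t=T(\varpi)$. We must solve $T(\varpi_\epsilon)=T(1+\epsilon T^l)$. With $\varpi_\epsilon=\varpi+\varpi T'(\varpi)Y$, this equation takes the form
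\[
Y+\varpi Y^2R(\varpi,Y)=\epsilon\,T^{l+1}/(\varpi T'^2),
\]
with $R$ regular. For large $l$ the right side is regular, and Hensel's lemma applies.
\end{proof}

These flows do not suffice if $p\mid m_P$ for many $P$, since then $o_P\geq1$ for all these points at the generic point of the boundary. Suppose that $z=0$ at $y$. We call $P\in\m$ {\it elementary} if $P\notin S$, $e_P=m_P$ and $o_P=1$. For such a point, write $e_P=Qe'$, where $Q>1$ is a power of $p$ and $p\nmid e'$. Write $\varphi_P=\varphi_0(1+\varphi_1t+\cdots)$. Then $\varphi_1$ is a unit at $y$. Put
\[
N_P:=e'(Q-1),\qquad u_P:=-\varphi_0(\varphi_1/e')^{e_P}.
\]

\begin{lm}\label{wild}
Let $P$ be elementary. Adjoin to $X_{(y)}$ a root $v_P$ of $v_P^{N_P}=zu_P$. Over $z\neq0$, the sheaf $\cK_P$ becomes a direct sum of sheaves $\cL_\psi(\xi/v_P)$. The constants $\xi$ lie in a finite subset of $k$ which depends only on $m_P$.
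\end{lm}

\begin{proof}
Put $e=e_P$ and $\alpha=\varphi_1/e'$. We have $f_P=t^e+z\varphi_P$. Work in the henselization of $X\times\mathbb{A}^1$ at $(y,0)$, and write
\[
\rho:=(\varphi_P/\varphi_0)^{1/e'}=1+\alpha t+t^2\rho_2.
\]
The equation $\rho_2+\rho\,t^{Q-2}Y^Q=\alpha Y$ has a solution in the residue field, and its derivative in $Y$ is a unit. So it has a solution $Y$. The new parameter $\tau=\alpha t(1+tY)$ satisfies $1+\tau=\rho(1+t^QY^Q)$. Hence $\tau^Q/(1+\tau)=\alpha^Qt^Q/\rho$, and the divisor $f_P=0$ is given by
\[
\tau^e=zu_P(1+\tau)^{e'}.
\]
After adjoining $v_P$ and inverting $z$, it is the disjoint union of $e'$ divisors $\tau^Q=(\zeta v_P)^{Q-1}(1+\tau)$, for suitable $N_P$-th roots of unity $\zeta$. Putting $\tau=\zeta v_P\tau'$ turns each of them into the $\mathbb{F}_Q$-torsor
\[
\tau'^Q-\tau'=1/(\zeta v_P).
\]
The sheaf $\cF$ is constant near $P$, so $\cK_P$ is trivialized by the product of these torsors. The characters of that product give the sheaves in the statement.
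\end{proof}

Let $\Gamma_P\subset k^\times$ be the finite set of the $\xi^{N_P}$, for the non-zero $\xi$ in Lemma \ref{wild}. If $z=0$ at $y$ and $E$ is a set of elementary points, put
\[
\mathfrak{i}_E:=\sum_{P\in\m\setminus E}\min\{m_P,\ o_P+l_P\}\,P.
\]
If $z\neq0$ at $y$, put $E=\emptyset$ and $\mathfrak{i}_E=\m$.

\begin{pr}\label{crit}
The morphism $\pi$ is locally acyclic at $y$ relative to $j_!\cK$ if the following hold for some $E$.

{\rm(a)} $\kappa-\deg\mathfrak{i}_E\geq2g-1$.

{\rm(b)} Let $I\subset E$ be a non-empty subset on which $N_P$ has a constant value $N_0$. Let $(\omega_P)_{P\in I}$ satisfy $\omega_P^{N_0}u_P(y)\in\Gamma_P$. Then the linear form $\gamma\mapsto\sum_{P\in I}\omega_P\gamma(P)$ on $\HH^0(C,\cO(D_0-\mathfrak{i}_E))$ is non-zero.
\end{pr}

\begin{proof}
Let $\cK'$ be $\bigotimes_{x\notin E}\cK_x$, extended by zero from $z\neq0$. It is preserved by the flows of Lemma \ref{velocity} at points outside $E$. It is also preserved by all translations of the $\varphi_P$ with $P\in E$, since it does not involve these coordinates. By (\ref{pp}), the span $\mathcal{V}$ of these velocities is identified with the space of sections of $\cO(D_0-\mathfrak{i}_E)/\cO(-\m)$, and $d\pi$ with the connecting map to $\HH^1(C,\cO(-\m))$. By (a), this map is onto. Its kernel is $\HH^0(C,\cO(D_0-\mathfrak{i}_E))$. If $E$ is empty, we conclude by Lemma \ref{flow}.1.

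Otherwise let $N$ be the least common multiple of the $N_P$ for $P\in E$. It is prime to $p$. Replace the coordinate $z$ by $z_1$, with $z=z_1^N$. This is allowed, as a sheaf is a direct summand of the direct image of its pull-back by this finite covering. Our flows lift and fix $z_1$. By Lemma \ref{wild}, it remains to treat the sheaves
\[
\cK'\otimes\cL_\psi\Bigl(\sum_{P\in E}\xi_P/v_P\Bigr),\qquad v_P=z_1^{N/N_P}u_P^{1/N_P}.
\]
If all $\xi_P$ vanish, use Lemma \ref{flow}.1 again. If not, let $N_0$ be the least $N_P$ with $\xi_P\neq0$. Let $I$ be the set of $P$ with $\xi_P\neq0$ and $N_P=N_0$. Then $\sum\xi_P/v_P=\beta/z_1^{N/N_0}$, where $\beta$ is regular and
\[
\beta\equiv\sum_{P\in I}\xi_Pu_P^{-1/N_0}\pmod{z_1}.
\]
Since $p\mid e_P$, we have $d\log u_P=d\log\varphi_0$. By (\ref{pp}), this form takes the value $-\gamma(P)$ on the vector of $\mathcal{V}\cap\ker d\pi$ given by $\gamma$. So $d\beta$ takes the value $N_0^{-1}\sum_{P\in I}\omega_P\gamma(P)$, where $\omega_P=\xi_Pu_P(y)^{-1/N_0}$. By (b), Lemma \ref{flow}.2 applies.
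\end{proof}

We now fix $c=(L,\phi)$ and estimate the dimension of the subset of $\PP(V)$ where this criterion fails. We use it only with $E$ empty, or with $E$ the set of all elementary points. Its hypotheses are invariant under scaling of $s$, and they define constructible sets. Partition $\PP(V)$ into finitely many irreducible locally closed {\it strata} on which the following are constant:
\begin{itemize}
\item the vanishing of $z$, and the integers $o_P$ when $z=0$;
\item the multiplicities of $D$ at the points of $\m\cup S$, and the multiset of its other multiplicities;
\item the truth of (a) and of (b), for both choices of $E$.
\end{itemize}

\begin{lm}\label{div}
Let $e\geq2$, and let $Z\subset C^i$ be an irreducible locally closed subset. Assume that for every $(x_1,\dots,x_i)\in Z$ there is a non-zero $s\in V$ with ${\rm div}(s)\geq e(x_1+\dots+x_i)$. Then $\dim Z\leq(h+g-1)/e+1$.
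\end{lm}

\begin{proof}
Put $d=\dim Z$. We may assume that the first $d$ coordinates map $Z$ dominantly to $C^d$. Suppose that $e(d-1)>h+g-1=\deg L(-\m)$. For $x_1,\dots,x_{d-1}\in U$, no non-zero element of $V_0$ vanishes on $e(x_1+\dots+x_{d-1})$. So at most one line of $V$ does. This leaves finitely many choices for $x_d$, a contradiction.
\end{proof}

For the locus of $p$-th powers, the next lemma should be compared with the computation of the singular locus in \cite{Short}.

\begin{lm}\label{dim}
Let $Z$ be a stratum.

1. If $z\neq0$ on $Z$, then $\dim Z\leq h/p+\max\{0,\kappa-\deg\m\}+O(1)$.

2. Suppose that $z=0$ on $Z$, and put $b=\sum_{P\in\m}(e_P-m_P)$. Then $\kappa\leq h-b+g-1$. For every divisor $\mathfrak{o}=\sum o'_PP$ with $0\leq o'_P\leq o_P$ and $\deg\mathfrak{o}\leq\max\{0,\kappa-2g+1\}$,
\[
\dim Z\leq\frac{h-b-\kappa}{p}+\kappa-\sum_P\Bigl(o'_P-\Bigl\lceil\frac{o'_P}{p}\Bigr\rceil\Bigr)+O(1).
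\]
\end{lm}

\begin{proof}
Pass to a finite covering of $Z$ on which the points of $D$ outside $\m\cup S$ are labeled. Project to the points whose multiplicity is divisible by $p$. In case 1, the image has dimension $\leq h/p+O(1)$ by Lemma \ref{div}. In case 2, we have $\deg(D-\m)=h+g-1$. This gives the bound for $\kappa$, and shows that there are at most $(h+g-1-b-\kappa)/p$ such points.

On a fiber of the projection, with its reduced structure, only the points of $D_0$ move. A tangent vector to it deforms $s$ to $s(1+\epsilon\gamma)$, with $\gamma\in\HH^0(C,\cO(D_0))$ defined up to a constant. The multiplicities along $D_0$ are prime to $p$, so $\gamma$ determines the tangent vector.

In case 1, $\gamma$ is constant modulo $\m$. So the fiber has dimension at most $h^0(\cO(D_0-\m))$, which proves 1.

In case 2, the deformation changes $\vartheta_P$ by $\epsilon t\gamma'$, and it preserves the condition $\vartheta_P\equiv0\bmod t^{o_P}$. So the coefficient of $t^l$ in $\gamma$ at $P$ vanishes if $0<l<o'_P$ and $p\nmid l$. There are $o'_P-\lceil o'_P/p\rceil$ such $l$. These conditions are independent, because $\HH^0(C,\cO(D_0))$ maps onto $\cO_{\mathfrak{o}}$. This proves 2.
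\end{proof}

\begin{lm}\label{pole}
Let $Z$ be a stratum in $\PP(V_0)$, of codimension $\sigma$ there, and let $E$ be the set of all its elementary points. Assume that
\[
2\sigma+4\leq h-g\qquad\text{and}\qquad\kappa-\deg\mathfrak{i}_E\geq\sigma+2g.
\]
Then {\rm(b)} holds on $Z$.
\end{lm}

\begin{proof}
Suppose not. Then (b) fails at a geometric generic point $s$ of $Z$, with values in an algebraic closure $\Omega$ of $k(Z)$, for some $I$ and $(\omega_P)$. If $|I|\leq\sigma+1$, evaluation maps $\HH^0(\cO(D_0-\mathfrak{i}_E))$ onto $\Omega^I$ by Riemann--Roch. This is impossible, so $|I|>\sigma+1$.

For $P\in I$, define linear forms $A_P,B_P$ on $V_0$ by
\[
s/\phi=t^{m_P}\bigl(A_P(s)+B_P(s)t+\cdots\bigr).
\]
They are well defined, since $m_P\geq2$. On $Z$ neither of them vanishes, and $\varphi_0=1/A_P$, $\varphi_1=-B_P/A_P$. Hence
\begin{equation}\label{omega}
\omega_P^{N_0}\in k^\times\cdot A_P(s)^{m_P+1}B_P(s)^{-m_P}.
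\end{equation}
By Riemann--Roch and the first assumption, the forms $A_P,B_P$ attached to any $\sigma+2$ points of $I$ are linearly independent.

We claim that, for some $P_0\in I$, a component $Z'$ of $\overline{Z}\cap\{B_{P_0}=0\}$ is not contained in $\{A_{P_0}=0\}$. Otherwise choose $\sigma+1$ points of $I$ and intersect $\overline{Z}$ with their hyperplanes $B_P=0$. The result is non-empty and has codimension $\leq2\sigma+1$ in $\PP(V_0)$. But it lies in a linear subspace of codimension $2\sigma+2$, which is absurd.

Let $T$ be the set of $P\in I$ such that $A_P$ or $B_P$ vanishes on $Z'$. Since $Z'$ has codimension $\sigma+1$, independence gives $|T|\leq\sigma+1$. Choose a valuation ring $R$ of $\Omega$ dominating the local ring of $\overline{Z}$ at the generic point of $Z'$. Scale $s$ to be a primitive vector of $V_0\otimes R$. By (\ref{omega}),
\begin{equation}\label{val}
\omega_P/A_P(s)\in R^\times\quad(P\in I\setminus T),\qquad\omega_{P_0}/A_{P_0}(s)\notin R.
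\end{equation}

Consider the effective divisor
\[
D_1:=D-D_0+\mathfrak{i}_E+\sum_{P\in T\setminus\{P_0\}}P\ \geq\m
\]
on $C_\Omega$, and extend it to $C_R$. Since $A_{P_0}(s)$ is a unit, its special fiber has multiplicity exactly $m_{P_0}$ at $P_0$. The degree of $L(-D_1)$ is $\kappa-\deg\mathfrak{i}_E-|T|+1\geq2g$. So there is $s'\in\HH^0(C_R,L(-D_1))$ with $A_{P_0}(s')\in R^\times$. We have $A_P(s')=0$ for $P\in T\setminus\{P_0\}$, and $A_P(s')\in R$ for all $P\in I$.

Now $\gamma=s'/s$ is a section of $\cO(D_0-\mathfrak{i}_E)$, and $\gamma(P)=A_P(s')/A_P(s)$. By (\ref{val}), exactly one term of $\sum_{P\in I}\omega_P\gamma(P)$ lies outside $R$. So the sum is non-zero, a contradiction.
\end{proof}

\begin{pr}\label{bad}
Let $Z$ be a stratum on which the hypotheses of Proposition \ref{crit} fail for both choices of $E$. Then $\dim Z\leq w+O(1)$.
\end{pr}

\begin{proof}
If $z\neq0$ on $Z$, then $\kappa\leq\deg\m+2g-2$. Lemma \ref{dim}.1 gives $\dim Z\leq h/p+O(1)$, and $h/p\leq w$. Assume from now on that $Z\subset\PP(V_0)$.

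Take $E$ empty. The failure of (a) gives $\kappa\leq\sum o_P+O(1)$. So in Lemma \ref{dim}.2 we can choose $\mathfrak{o}$ with $\kappa-O(1)\leq\deg\mathfrak{o}\leq\kappa$. Let $\nu'$ be the number of $P\in\m$ with $p\mid e_P$. Then $\sum\lceil o'_P/p\rceil\leq\kappa/p+\nu'$, and therefore
\[
\dim Z\leq\frac{h-b}{p}+\nu'+O(1).
\]
We have $\nu'\leq\nu$ and $\nu'\leq(\deg\m+b)/p$. This gives the bounds $h/p+\nu+O(1)$ and $n/p+O(1)$.

It remains to show that the codimension $\sigma$ of $Z$ in $\PP(V_0)$ is at least $h/4-O(1)$. We may assume that $2\sigma+4\leq h-g$. Take for $E$ the set of all elementary points. Since (a) or (b) fails, Lemma \ref{pole} gives
\[
\kappa\leq\deg\mathfrak{i}_E+\sigma+2g\leq\sum_{P\notin E}o_P+\sigma+O(1).
\]
Choose $\mathfrak{o}\leq\sum_{P\notin E}o_PP$ of the largest degree allowed in Lemma \ref{dim}.2, in such a way that $0<o'_P<o_P$ for at most one $P$. Then $\kappa\leq\deg\mathfrak{o}+\sigma+O(1)$.

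Put $\theta=\sum\lfloor o'_P/2\rfloor$. If $o'_P\geq2$, then $o'_P\leq3\lfloor o'_P/2\rfloor$. If $o'_P=1$, then $e_P>m_P$, or $P\in S$, or $P$ is the one truncated point, because $P$ is not elementary. Hence
\begin{equation}\label{k1}
\kappa\leq3\theta+b+\sigma+O(1).
\end{equation}
On the other hand, Lemma \ref{dim}.2 and $p\geq2$ give
\begin{equation}\label{k2}
2\sigma\geq h+b-\kappa+2\theta-O(1).
\end{equation}
As $\kappa\leq h-b+O(1)$, the inequality (\ref{k2}) implies $\theta\leq\sigma+O(1)$. Substituting (\ref{k1}) in (\ref{k2}), we get $3\sigma\geq h-\theta-O(1)\geq h-\sigma-O(1)$.
\end{proof}

\section{Proofs}\label{pro}

We need one more lemma, which describes the generic fiber of the Abel--Jacobi map. Over $k$, use a point of $U$ to identify each $\Pic^n$ with $J:=\Pic^0$. Let $\mathcal{X}$ be the set of lisse sheaves $\cL$ of rank one on $J$ which are multiplicative, and whose pull-back to $U$ is a generic constituent of $\cF$. Here multiplicative means that the pull-back of $\cL$ by the group law is $\cL\boxtimes\cL$.

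For a dense open $U'\subset U$ and large $N$, the map $\pi_1(U'^N)\to\pi_1(J)$ is surjective. Indeed, $U'^N\to U'^{(N)}$ has fibers consisting of one point, and $U'^{(N)}$ is open in an affine bundle over $J$. In particular, a multiplicative sheaf is determined by its pull-back to $U'$.

\begin{lm}\label{gen}
For $i>0$, every simple constituent of $\pH^i(R\AJ_!\cK[n])$ is of the form $\cL[\dim J]$ with $\cL\in\mathcal{X}$.
\end{lm}

\begin{proof}
Let $a:J\times U\to J$ be the addition, and put $T(M):=Ra_!(M\boxtimes\cF[1])$. The complex in question is obtained by applying $T$ to the skyscraper sheaf at the origin $n$ times. For perverse $M$, we have $T(M)\in{}^pD^{\leq1}$. For $\cL\in\mathcal{X}$, the complex $T(\cL)$ is the tensor product of $\cL$ with a constant complex. By induction on $n$, it therefore suffices to treat a simple constituent $Q$ of $\pH^1T(M)$, where $M$ is simple.

The morphism $a$ is smooth of relative dimension $1$ with connected fibers. By \cite[4.2.6]{BBD}, the perverse sheaf $a^*Q[1]$ is a simple constituent of $M\boxtimes\cF[1]$. Its support maps onto $U$. So on $J\times U'$, for some dense open $U'\subset U$, we have
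\[
a^*Q\cong M\boxtimes\mathcal{G},
\]
where the lisse sheaf $\mathcal{G}$ is a generic constituent of $\cF$. Restricting to $J\times\{x\}$, we see that $\mathcal{G}$ has rank one and that the translate of $Q$ by $x$ is $M$. The differences of points of $U'$ generate $J(k)$. So $Q$ is invariant under all translations. Thus $Q=\cL[\dim J]$ for an irreducible lisse sheaf $\cL$, and $M\cong Q$.

By iteration, the pull-back of $\cL$ to $J\times U'^N$ is $\cL\boxtimes\mathcal{G}^{\boxtimes N}$. The surjectivity of $\pi_1(U'^N)\to\pi_1(J)$ now shows that $\cL$ has rank one and is multiplicative. Its pull-back to $U'$ is $\mathcal{G}$.
\end{proof}

\noindent(Proof of Theorem \ref{main2})
1. Take the closure of the union of the strata in Proposition \ref{bad}, and apply Proposition \ref{crit}.

2. Let $(T,0)\to(\Pic^n,c)$ be a morphism from a smooth pointed curve. Let $\Phi$ be the complex of vanishing cycles of the pull-back of $j_!\cK$. This pull-back is a sheaf on a scheme of dimension $h+1$. So $\Phi[h]\in{}^pD^{\leq0}$ by \cite[\S4]{Ill}. By 1, $\Phi$ is supported in dimension $\leq w+A$. Hence $\HH^i(\pi^{-1}(c),\Phi)=0$ for $i>h+w+A$. Since $\pi$ is proper, the sheaf $\mathcal{R}^i:=R^i\AJ_!\cK$ becomes lisse on every smooth curve if $i\geq h+w+A+2$.

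We have $\dim J=n-h$. So on a dense open subset of $\Pic^n$, the shift $\mathcal{R}^i[\dim J]$ agrees with $\pH^{i-h}(R\AJ_!\cK[n])$. By Lemma \ref{gen}, the latter is $\mathcal{M}[\dim J]$, where $\mathcal{M}$ is a lisse sheaf on $\Pic^n$ with constituents in $\mathcal{X}$. As $\Pic^n$ is normal, the generic isomorphism extends to a morphism $\mathcal{R}^i\to\mathcal{M}$. Take a smooth curve through any given point which meets the open subset. On it we get a morphism of lisse sheaves which is generically an isomorphism. Therefore $\mathcal{R}^i\cong\mathcal{M}$.
\qed

\medskip

\noindent(Proof of Theorem \ref{main})
The trace functions of $\cF^{(n)}$ and $\cF^{[n]}$ are $\lambda$ and $(-1)^n\mu$. Taking the logarithmic derivative of the Euler product, we see that in degree $n$
\[
\Lambda=\sum_{a+b=n}(-1)^ba\cdot{\rm tr}_{\cF_{a,b}}.
\]
So it is enough to treat the trace function $f$ of $\cF_{a,b}$, with a bound $An^A(4r+1)^nq^{(h+w)/2}$. Put $\Sigma(c):=\sum_{[D]=c}f(D)$. By the trace formula,
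\[
\Sigma(c)=\sum_i(-1)^i\,{\rm tr}\bigl({\rm Fr}_c\,|\,R^i\AJ_!\cF_{a,b}\bigr).
\]
Write $\Sigma=\Sigma_++\Sigma_-$, where $\Sigma_+$ collects the degrees $i\geq h+w+A+2$.

The fiber of $\AJ$ is $\PP(V)\setminus\PP(V_0)$, a difference of two linear subspaces of $|L|$. Proposition \ref{betti} and Deligne's bound for weights \cite[3.3.1]{Weil} give, for all $c$,
\begin{equation}\label{low}
|\Sigma_-(c)|\leq An^A(4r+1)^nq^{(h+w)/2}.
\end{equation}

Since $\cF_{a,b}$ is a direct summand of $\cK$, Theorem \ref{main2}.2 applies to the sheaves which make up $\Sigma_+$. Let $\mathcal{N}$ be an irreducible constituent over $\Fq$ of one of them. Over $k$ it is a sum of elements of $\mathcal{X}$, which form one orbit under Frobenius. If this orbit has more than one element, the trace function of $\mathcal{N}$ on $\Fq$-points is zero. Otherwise its element descends to a multiplicative sheaf over $\Fq$, and so comes from a character $\chi\in\Xi$. The trace function of $\mathcal{N}$ then transforms by $\chi$ under translation by $\Pic^0(\Fq)$.

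Let $\Pi$ be the projection from the functions on $\Pic^n(\Fq)$ to the sum of the eigenspaces of the $\chi\in\Xi$. We have just shown that $\Pi\Sigma_+=\Sigma_+$. By definition, $\Pi\Sigma=M_f$. Hence
\[
\Sigma-M_f=\Sigma_--\Pi\Sigma_-.
\]
The norm of $\Pi$ for the supremum norm is at most $\#\Xi\leq r$. The theorem follows from (\ref{low}).
\qed

\medskip

\noindent(Proof of Corollary \ref{level})
We have $h\geq\varepsilon n-g$, so $(6r)^n\leq q^{\varepsilon n/16}\leq q^{(h+g)/16}$. Also $(h+w)/2\leq7h/8$. This gives the first estimate.

For the second, we must discard from the sum of $\Lambda$ the divisors $eP$ with $e\geq2$. The divisors in $|L|$ which are divisible by $e$ are the images of the linear systems $|L'|$ with $L'^{\otimes e}\cong L$. There are at most $e^{2g}$ such $L'$, and each image has degree $\leq e^{n/e}\leq2^n$. By B\'ezout's inequality, the degrees of the components of their intersection with $\PP(V)$ add up to at most $e^{2g}2^n$. By Lemma \ref{div}, these components have dimension $\leq h/2+O(1)$. An affine variety of dimension $d$ and degree $\delta$ has at most $\delta q^d$ points over $\Fq$. So the prime powers contribute $O(n^{2g+2}2^nq^{h/2})$, which is $O(q^{15h/16})$.
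\qed

\end{document}
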